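# The Hopf–Oleinik lemma in Lipschitz domains: a necessary and sufficient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe, up to bounded factors, the rates at which positive solutions of non-divergence elliptic equations vanish at a boundary point of a Lipschitz domain. They are exponentials of signed integrals of the boundary against doubling measures. This gives a geometric characterization of the points where the Hopf–Oleinik lemma holds for all uniformly elliptic operators, and of those where the boundary Lipschitz estimate holds. No flatness, convexity or sign condition is assumed. The same conditions are necessary and sufficient for parabolic equations when the motion of the boundary is Dini.

## 1. Introduction

The Hopf–Oleinik lemma and the boundary Lipschitz estimate hold for every uniformly elliptic operator
$$\mathcal Lu=\sum_{i,j}a_{ij}(x)\,\partial_{ij}u$$
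when the boundary is $C^{1,\mathrm{Dini}}$, and both can fail when it is only $C^1$. Torres-Latorre [Tor26] and Andrade and Torres-Latorre [AT26] bound the possible loss in terms of the $C^1$ modulus of continuity. However, a modulus of continuity cannot decide at which points these estimates hold. It sees neither the size of the set where the boundary is far from flat, nor the compensation between different scales.

In this paper we decide this question for all Lipschitz domains. We obtain the answer from a two-sided formula for the growth of solutions. Its exponent is linear in the function that defines the boundary, and it has no error term, however large the Lipschitz constant is.

### 1.1. Main results

Let $\Omega=\{x_n>\Gamma(x')\}$, where $\Gamma$ has Lipschitz constant $L$ and $\Gamma(0)=0$. We test $\Gamma$ against *balanced measures* (Definition 2.2). These are doubling measures $\nu$ on a punctured ball $B'_{2R}\setminus\{0\}$ of $\mathbb R^{n-1}$ that scale like $|y|^{-n}dy$ and have bounded truncated first moments. We write
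$$I_\nu(\rho):=\int_{\rho\le|y|<R}\Gamma(y)\,d\nu(y).$$

Our first result identifies the possible growth rates.

**Theorem 1.1.** *(a) Let $\mathcal L$ be as in (2.1), and let $u$ be a positive solution of $\mathcal Lu=0$ in $\Omega\cap B_1$ that vanishes on $\partial\Omega\cap B_1$. Then there is an $M$-balanced measure $\nu$ of radius $R$ such that*
$$\frac1C\,e^{-I_\nu(\rho)}\le\frac{u(\rho e_n)}{\rho\,u(e_n/2)}\le C\,e^{-I_\nu(\rho)},\qquad 0<\rho<R.$$
*The constants $M$, $R$ and $C$ depend only on $n$, $L$ and the ellipticity constants.*

*(b) Conversely, let $\nu$ be $M$-balanced and let $0<\varepsilon\le\varepsilon_0(n,L,M)$. Then there is an operator as in (2.1), with coefficients smooth in $\Omega$, whose positive solutions vanishing on $\partial\Omega$ near $0$ satisfy*
$$u(\rho e_n)\simeq\rho\,e^{-\varepsilon I_\nu(\rho)}\qquad\text{as }\rho\to0.$$

We say that $\Omega$ has the *Hopf property* at $0$ if the Hopf–Oleinik lemma holds there for every uniformly elliptic operator, and we define the *Lipschitz property* likewise (Definition 2.1).

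**Theorem 1.2.** *$\Omega$ has the Hopf property at $0$ if and only if*
$$\sup_\rho I_\nu(\rho)<+\infty\quad\text{for every balanced measure }\nu. \tag{H}$$
*It has the Lipschitz property at $0$ if and only if*
$$\inf_\rho I_\nu(\rho)>-\infty\quad\text{for every balanced measure }\nu. \tag{L}$$

The integrals are signed. For example, near $0$ let
$$\Gamma(y)=|y|\big(s^{-1}\varphi_1(s)-s^{-1/2}\varphi_2(s)\big),\qquad s=\log(1/|y|),$$
where $\varphi_1,\varphi_2\ge0$ are nonzero smooth periodic functions with disjoint supports. This $C^1$ domain contains no Dini paraboloid with vertex at $0$, and $\int\Gamma^+|y|^{-n}dy=\infty$. Still, it has the Hopf property, because $I_\nu(e^{-s})\le C\log s-c\sqrt s$ for large $s$.

Next, we determine to what extent the Dini condition is necessary. For a measure $\mu$, set
$$\beta_\mu(r):=\inf_\ell\frac{1}{r\,\mu(B_r')}\int_{B'_r}|\Gamma-\ell|\,d\mu,\qquad \beta_\infty(r):=\inf_\ell\frac1r\sup_{B_r'}|\Gamma-\ell|,$$
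where $\ell$ ranges over linear functions.

**Theorem 1.3.** *(a) $\Omega$ has both the Hopf and the Lipschitz property at $0$ if and only if*
$$\int_0\beta_\mu(r)\,\frac{dr}r<\infty\quad\text{for every measure $\mu$ that is doubling near }0.$$

*(b) In that case, $\Gamma$ is differentiable at $0$ and $\int_0\beta_\infty(r)^{1+\varepsilon}\frac{dr}{r}<\infty$ for every $\varepsilon>0$. This can fail for $\varepsilon=0$, even if $\Gamma\in C^1$.*

*(c) If $\Gamma\ge0$, the Hopf property is equivalent to the convergence near $0$ of*
$$\int\frac{|\Gamma(y)|}{|y|}\,\frac{d\mu(y)}{\mu(B'_{|y|})}$$
*for every such $\mu$. If $\Gamma\le0$, the Lipschitz property is equivalent to the same condition.*

Finally, we consider parabolic equations. Let $\omega$ be a modulus of continuity, let $\varrho=|x'|+|t|^{1/2}$, and let $\mathcal O\subset Q_1$ be relatively open. We compare $\mathcal O$ with the cylinder over $\Omega$ through the conditions
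$$\{x_n>\Gamma(x')+\varrho\,\omega(\varrho)\}\cap Q_1\subset\mathcal O, \tag{1.1}$$
$$\mathcal O\subset\{x_n>\Gamma(x')-\varrho\,\omega(\varrho)\}. \tag{1.2}$$

**Theorem 1.4.** *(a) Assume (1.1), and let $u>0$ satisfy $\partial_tu-\mathcal Lu\ge0$ in $\mathcal O$. Then, for some balanced $\nu$ and all small $\rho$,*
$$u(\rho e_n,0)\ge c_u\,\rho\exp\Big(-I_\nu(\rho)-C\int_\rho^1\omega(s)\frac{ds}s\Big).$$

*(b) Assume (1.2), and let $u\in C(\overline{\mathcal O})$ satisfy $\partial_tu-\mathcal Lu\le0$ in $\mathcal O$ and $u\le0$ on the boundary of $\mathcal O$ relative to $Q_1$. Then, for some balanced $\nu$ and all small $\rho$,*
$$\sup_{\mathcal O\cap Q_\rho}u\le C_u\,\rho\exp\Big(-I_\nu(\rho)+C\int_\rho^1\omega(s)\frac{ds}s\Big).$$

*(c) Let $\mathcal O$ be a parabolic Lipschitz domain satisfying (1.1) and (1.2) with $\omega$ Dini. Then $\mathcal O$ has the parabolic Hopf property at $(0,0)$ if and only if (H) holds, and the parabolic Lipschitz property if and only if (L) holds.*

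For $\Gamma=0$, parts (a) and (b) give the rates of [AT26] for the homogeneous problem. Part (c) applies at every lateral point of a domain that is Lipschitz in space and time, as in the Stefan problem [ACS96], with $\Gamma$ describing the time slice. We do not obtain a characterization when the dependence on time is rougher than Dini.

### 1.2. Background

The lemma of Hopf [Hop52] and Oleinik [Ole52] was extended to $C^{1,\mathrm{Dini}}$ boundaries by Widman, Khimchenko, Kamynin and Lieberman, among others; see the survey [AN22]. Lian, Xu and Zhang [LXZ19] allowed the approximating planes to rotate with the scale.

Converse results were known for special geometries. Safonov [Saf08] discusses the sharpness of the Dini condition for bodies of revolution, and Apushkinskaya and Nazarov [AN16] proved its necessity for convex domains. To our knowledge, no necessary and sufficient condition for this class of operators was known in general Lipschitz, or even $C^1$, domains.

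For the Laplacian the question belongs to the angular derivative problem. If one of the integrals $\int\Gamma^\pm|y|^{-n}dy$ converges, then linear growth is equivalent to the convergence of the other [BW86, Car88, Gar91]. When both diverge, higher order terms in $\Gamma$ intervene; see the asymptotic formula of Kozlov and Maz'ya [KM05]. In Theorem 1.1 such terms are absorbed into the measure.

The proof of Theorem 1.1(a) builds on Safonov's use of linear solutions together with the boundary Harnack inequality [Saf08]. One step is an almost positivity argument in the spirit of De Silva and Savin [DS20]. The new point is that harmonic measure seen from the origin can be truncated so that its first moment is exactly vertical.

For part (b) we construct a positive definite solution of $\sum\partial_{ij}G_{ij}=0$, which provides an operator and an adjoint solution at once. Building coefficients from a doubling measure goes back, in divergence form, to [BA56, CFK81]. Non-divergence operators with singular harmonic measure appear in [MMS82, Wu96]. Our parabolic barriers adapt the functions $u\pm u^{1+\delta}$ of [ACS96].

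### 1.3. Plan of the paper

Section 2 contains the definitions and Section 3 some auxiliary results. Sections 4, 5 and 6 construct, respectively, the boundary measure of an operator, the adjoint solution associated with a measure, and the parabolic barriers. The main theorems are proved in Section 7.

## 2. Preliminaries

### 2.1. Setting

Let $n\ge2$. Balls in $\mathbb R^n$ and $\mathbb R^{n-1}$ are denoted by $B_r(x)$ and $B_r'(y)$, and $Q_r:=B_r'\times(-r,r)\times(-r^2,0]$. We set
$$\Omega_r:=\Omega\cap B_r,\qquad d(x):=x_n-\Gamma(x'),\qquad\hat y:=(y,\Gamma(y)).$$
We write $a\simeq b$ if $a/b$ is bounded above and below by positive constants. For matrix fields, $G:H:=\operatorname{tr}(GH)$ and $\operatorname{div}^2G:=\sum\partial_{ij}G_{ij}$.

An *operator* is
$$\mathcal Lu=A:D^2u,\qquad \lambda I\le A\le\Lambda I, \tag{2.1}$$
with $A$ symmetric and measurable, for some $0<\lambda\le\Lambda$. In parabolic statements $A$ may also depend on $t$. The corresponding Pucci operators are $\mathcal M^\pm$. Solutions, subsolutions and supersolutions are continuous and belong to $W^{2,n}_{\rm loc}$, or to $W^{2,1}_{n+1,\rm loc}$ in the parabolic case. Boundary values are taken continuously.

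A *modulus of continuity* is continuous, strictly increasing and zero at $0$. It is *Dini* if $\int_0\omega(s)\frac{ds}{s}<\infty$. A *parabolic Lipschitz domain* is the epigraph of a function that is Lipschitz in $x'$ and $\frac12$-Hölder in $t$.

**Definition 2.1.** $\Omega$ has the *Hopf property* at $0$ if, for every operator, every positive supersolution in some $\Omega_r$ satisfies $\liminf_{\rho\to0}u(\rho e_n)/\rho>0$.

It has the *Lipschitz property* at $0$ if, for every operator, every subsolution in some $\Omega_r$ with $u\le0$ on $\partial\Omega\cap B_r$ satisfies $u(x)\le C|x|$ near $0$.

The parabolic properties are defined in the same way, using $u(\rho e_n,0)/\rho$ and $|x|+|t|^{1/2}$.

**Definition 2.2.** A Radon measure $\nu$ on $B'_{2R}\setminus\{0\}$ is *$M$-balanced of radius $R$* if, for all $0<|y|\le R$ and $0<\rho<R$:

- (B1) $\nu(B'_{2s}(y))\le M\,\nu(B'_s(y))$ whenever $0<s\le|y|/4$;
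- (B2) $M^{-1}\le|y|\,\nu(B'_{|y|/4}(y))\le M$;
- (B3) $\big|\int_{\rho\le|z|<R}z\,d\nu(z)\big|\le M$.

It is *balanced* if this holds for some $M$ and $R$.

A Radon measure $\mu$ is *doubling near $0$* if $0<\mu(B'_{2s}(y))\le M\mu(B_s'(y))$ for all balls $B'_{2s}(y)$ contained in a fixed neighborhood of $0$.

By (B2), a dyadic annulus of radius $r$ has $\nu$-measure $\simeq1/r$, so it contributes $O(L)$ to $I_\nu$. In particular, reducing $R$ changes $I_\nu$ only by a constant.

### 2.2. Invariances

The dilation $\Gamma\mapsto\Gamma(r\,\cdot)/r$, $\nu\mapsto r\nu(r\,\cdot)$ preserves (B1)–(B3) and the integrals of $\Gamma$.

The stretching $(x',x_n)\mapsto(x',\epsilon x_n)$ sends operators to operators, with different ellipticity constants. It sends $\Gamma$ to $\epsilon\Gamma$ and $I_\nu$ to $\epsilon I_\nu$. Since positive multiples of balanced measures are balanced, we may take $L$ as small as we wish.

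In Sections 3–5 we assume $L\le1/10$.

## 3. Auxiliary results

We use the Krylov–Safonov and Alexandrov–Bakelman–Pucci estimates freely. The Dirichlet problem for $\mathcal M^\pm v=0$ in a Lipschitz domain has a solution, and it satisfies interior $C^{2,\alpha}$ estimates [CC95]. In particular, it solves a linear equation of the form (2.1).

We also need the Carleson estimate and the boundary Harnack inequality.

**Theorem 3.1** ([Bau84, FGMS88]; see also [Saf08, DS20]). *Let $z\in\partial\Omega$ and $z^*=z+re_n/2$. Let $u>0$ and $v$ be classical solutions of $\mathcal Lu=\mathcal Lv=0$ in $\Omega\cap B_r(z)$ that vanish on $\partial\Omega\cap B_r(z)$. Then, in $\Omega\cap B_{r/2}(z)$,*
$$u\le C(d/r)^\alpha u(z^*),\qquad \frac{|v|}{u}\le C\,\frac{\sup|v|}{u(z^*)},$$
*and $v/u$ is Hölder continuous up to the boundary. If $v>0$, then $v/u\simeq v(z^*)/u(z^*)$ there. The constants depend only on $n,\lambda,\Lambda$.*

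The next three lemmas concern measures. Their constants depend on $n$ and $M$.

**Lemma 3.2.** *Let $\nu$ satisfy (B1) and (B2), and let $S=\{2^{-N}r\le|y|<r\}$ with $r\le R$ and $N\in\mathbb N$. Then $\int_S(\xi\cdot y)^+d\nu\ge cN|\xi|$ for all $\xi$. Every vector of length at most $cN$ equals $\int_Sy\,\chi\,d\nu$ for some Borel function $0\le\chi\le1$.*

*Proof.* For $|\xi|=1$, the annulus $\{s/2\le|y|<s\}$ contains $B'_{3s/16}(3s\xi/4)$. Thus (B2) gives the first claim. The vectors $\int_Sy\chi\,d\nu$ form a compact convex set whose support function is $\int_S(\xi\cdot y)^+d\nu$, which gives the second. ∎

**Lemma 3.3.** *Let $\nu$ be $M$-balanced of radius $1$. There is $\theta\le1/8$ such that, with $r_k=\theta^k$, there are Borel functions $0\le\psi_k\le1$, $k\ge0$, vanishing outside $\{r_{k+2}\le|y|<r_k\}$ and satisfying*
$$\sum_k\psi_k=1\ \text{ in }B'_{r_1}\setminus\{0\},\qquad\int y\,\psi_k\,d\nu=0.$$
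*The numbers $\gamma_k:=\int\Gamma\psi_k\,d\nu$ satisfy $|\gamma_k|\le CL$, and $\sum_{k<j}\gamma_k=I_\nu(\rho)+O(L)$ for $r_{j+1}\le\rho<r_j$.*

*Proof.* Take $\theta=2^{-N}$ with $cN\ge M$ and $N\ge3$. By (B3) and Lemma 3.2, there are functions $0\le\chi_k\le1$, equal to $1$ on $\{r_k\le|y|<1\}$ and to $0$ outside $\{r_{k+1}\le|y|<1\}$, with $\int y\chi_k\,d\nu=0$. Set $\psi_k=\chi_{k+1}-\chi_k$. The statements on $\gamma_k$ follow from (B2). ∎

Let $A_k:=\{2^{-k-1}\le|y|<2^{-k}\}$.

**Lemma 3.4.** *(i) If $\nu$ satisfies (B1) and (B2), then $\mu=|y|^n\nu$ is doubling near $0$ and $\mu(B_r')\simeq r^{n-1}$.*

*(ii) If $\mu$ is doubling near $0$, there is a balanced measure $\nu\simeq\mu/(|y|\,\mu(B'_{|y|}))$.*

*Proof.* (i) For $s\le|y|/4$, doubling follows from (B1). For $s>|y|/4$, the ball $B'_s(y)$ contains a ball $B'_{s/8}(y_0)$ with $s/2\le|y_0|\le5s$. Hence $\mu(B'_s(y))\simeq s^{n-1}$.

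(ii) The measure $\nu_0=\mu/(|y|\mu(B'_{|y|}))$ satisfies (B1) and (B2) in a small ball. By Lemma 3.2, there is $0\le g\le C$ with $\int_{A_k}y(1+g)\,d\nu_0=0$ for all large $k$. Take $\nu=(1+g)\nu_0$. ∎

## 4. Boundary measures

In this section $\mathcal L$ has smooth coefficients in $\mathbb R^n$, and constants depend only on $n,\lambda,\Lambda$. Let $u\in C(\overline{\Omega_1})$ be a positive solution that vanishes on $\partial\Omega\cap B_1$, and write $U(r):=u(re_n)$. By the Harnack inequality, $U(r)\simeq U(r/2)$ for $r\le1/2$.

Let $h^x$ be the $\mathcal L$-harmonic measure of $\Omega_1$, and let $H_f(x):=\int f\,dh^x$. If $f$ is a bounded Borel function that vanishes near $0$, Theorem 3.1 allows us to define
$$\kappa(f):=\lim_{x\to0}\frac{H_f(x)}{u(x)}.$$
It also gives
$$\kappa(E)\simeq\frac{h^{re_n/2}(E)}{U(r)}\qquad\text{for Borel }E\subset\partial\Omega_1\setminus B_r,\quad r\le\tfrac12. \tag{4.1}$$
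Hence $\kappa$ is a Radon measure on $\partial\Omega_1\setminus\{0\}$. Let $\Delta_s(y)$ be the graph of $\Gamma$ over $B_s'(y)$.

**Lemma 4.1.** *For $0<|y|\le1/4$ and $s\le|y|/4$,*
$$\kappa(\Delta_{2s}(y))\le C\kappa(\Delta_s(y)),\qquad\kappa(\Delta_{|y|/4}(y))\simeq1/U(|y|).$$

*Proof.* Use (4.1) with $r=|y|/2$. Let $h_1$ and $h_2$ be the harmonic measures of $\Delta_s(y)$ and $\Delta_{2s}(y)$, as functions of the pole. Theorem 3.1 applied to $1-h_1$, followed by the Harnack inequality, gives $h_1\simeq h_2\simeq1$ at points at distance $\simeq s$ from both $\hat y$ and $\partial\Omega_1$. This settles the case $s\ge|y|/100$.

For smaller $s$, Theorem 3.1 gives $h_1\simeq h_2$ on $\Omega\cap\partial B_{6s}(\hat y)$. The maximum principle extends this to $\Omega_1\setminus B_{6s}(\hat y)$. ∎

The following truncation is the key to Theorem 1.1(a).

**Proposition 4.2.** *There is $\vartheta\in(0,1/4)$ with the following property. For every $r\le1/4$, there is a Borel function $0\le\chi\le1$, with $\chi=0$ in $B_{\vartheta r}$ and $\chi=1$ outside $B_r$, such that*
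$$\int z\,\chi(z)\,d\kappa(z)=m\,e_n,\qquad m\simeq\frac r{U(r)}.$$

*Proof.* Call $\chi$ admissible if $0\le\chi\le1$, $\chi=0$ in $B_{\vartheta r}$ and $\chi=1$ outside $B_r$. The vectors $\int z\chi\,d\kappa$, with $\chi$ admissible, form a compact convex set $\mathcal V$.

Let $p(x)=\xi\cdot x$ with $|\xi|=1$. Since $H_p=p$, we have $|H_{\chi p}|\le2r$ in $\Omega_r$. Theorem 3.1 in $B_{\vartheta r}$ then gives $|\kappa(\chi p)|\le C_\vartheta\,r/U(r)$.

It remains to show that $\mathcal V$ meets the ray $\{me_n:m\ge c_0r/U(r)\}$. If it did not, strict separation would give a unit vector $\xi$ with $\xi_n\ge0$ and $\kappa(\chi p)<c_0r/U(r)$ for all admissible $\chi$.

So fix a unit vector $\xi$ with $\xi_n\ge0$, and choose $\chi=\mathbf 1_{\{p>0\}}$ on $B_r\setminus B_{\vartheta r}$. We will prove that $\kappa(\chi p)\ge c_0r/U(r)$. Put $w=H_{\chi p}$. Its boundary data are nonnegative on $\partial\Omega\cap B_r$, and $w\ge p-\vartheta r$ in $\Omega_1$.

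*Step 1: the negative part of $w$ decays faster than linearly.* Extend $v=(-w-\vartheta r)^+$ by zero outside $\Omega$. It is a continuous viscosity subsolution in $B_r$, and $v\le p^-$.

Suppose that $v\le ap^-$ in $B_s$, where $s\le r$. Then $ap^--v$ is a nonnegative supersolution in the half-ball $B_s\cap\{p<0\}$. Let
$$x_s:=\tfrac s2\big(e_n+\xi/4\big).$$
Because $\xi_n\ge0$, the ball $B_{s/100}(-x_s)$ lies outside $\Omega$, and $p\le-s/10$ on it. Thus $ap^--v\ge as/10$ on this ball.

The usual Hopf barrier in the half-ball gives $ap^--v\ge c\,ap^-$ in $B_{s/2}$. Iterating, we find $\beta>0$, independent of $\vartheta$, such that
$$v\le C(s/r)^\beta s\quad\text{in }B_s,\qquad s\le r.$$

*Step 2: positivity.* Take $s=\delta r$ and $\vartheta=\delta^{1+\beta}$, with $\delta$ small. By Step 1, $w\ge-\epsilon s$ in $\Omega_s$, where $\epsilon=C\delta^\beta$. On the other hand,
$$w(x_s)\ge s/8-\vartheta r\ge s/16.$$
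By the Harnack inequality, $w+\epsilon s\ge c_1s$ on $\Sigma:=\partial B_{s/2}\cap\{x_n>s/4\}$.

Let $h_1$ and $h_2$ be the harmonic measures in $\Omega_{s/2}$ of $\Sigma$ and of $\overline\Omega\cap\partial B_{s/2}$. By the maximum principle,
$$w\ge c_1s\,h_1-\epsilon s\,h_2\quad\text{in }\Omega_{s/2}.$$
Theorem 3.1 gives $h_1\simeq h_2\simeq u/U(s)$ in $\Omega_{s/4}$, with constants independent of $\delta$. Fixing $\delta$ small, we obtain $\kappa(\chi p)\ge cs/U(s)\ge c_0r/U(r)$. ∎

## 5. Adjoint solutions

We now start from a measure and construct a matrix field $G$ with $\operatorname{div}^2G=0$. The building blocks are superpositions of one-dimensional fundamental solutions along rays.

Fix a smooth function $\phi\ge0$ on the unit sphere that depends only on the last coordinate, has integral $1$, and is positive exactly on $\{|\zeta'|<\zeta_n\}$. Define
$$K(x):=\phi\Big(\frac x{|x|}\Big)\frac{x\otimes x}{|x|^n},\qquad P(x):=\frac{K(x)}{a_0|x|},\qquad a_0:=\int\phi(\zeta)\,\zeta_n\,d\zeta.$$
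Both fields are positive semidefinite. For $w\in C_c^\infty(\mathbb R^n)$, polar coordinates give
$$\int K:D^2w=\int\phi(\zeta)\int_0^\infty s\,\partial_s^2[w(s\zeta)]\,ds\,d\zeta=w(0),$$
and similarly $\int P:D^2w=-\partial_nw(0)$. Therefore
$$\operatorname{div}^2K=\delta_0,\qquad\operatorname{div}^2P=\partial_n\delta_0=\operatorname{div}^2(\partial_nK). \tag{5.1}$$

**Lemma 5.1.** *There is a smooth symmetric field $E$ on $\mathbb R^n\setminus\{0\}$, supported in $\{|x'|\le2x_n\}$, such that $\operatorname{div}^2E=0$ away from $0$, $E=P$ in $B_{1/8}$, and $E=\partial_nK$ outside $B_1$.*

*Proof.* Let $\tau(x_n)$ be smooth, equal to $1$ for $x_n\le1/5$ and to $0$ for $x_n\ge1/4$. The field $T=\tau(P-\partial_nK)$ is integrable and compactly supported. By (5.1), $g=\operatorname{div}^2T$ is smooth and compactly supported in the convex set
$$O=\{|x'|<2x_n,\ 1/6<x_n<1/3\}.$$
Moreover, $g$ is orthogonal to affine functions.

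A function in $C_c^\infty(O)$ with mean zero is the divergence of a field in $C_c^\infty(O)$ [Gal11, Section III.3]. So $g=\operatorname{div}X$ with $X\in C_c^\infty(O)$. Since $\int X_i=-\int x_ig=0$, each $X_i$ is again such a divergence. Symmetrizing, we get $g=\operatorname{div}^2Y$ with $Y\in C_c^\infty(O)$ symmetric. Take $E=\partial_nK+T-Y$. ∎

Given a balanced measure $\nu$, we define in $\Omega$ near the origin
$$W(x):=\begin{cases}|x|^{1-n}&\text{if }|x'|\le16\,d(x),\\[2pt] d(x)^{2-n}\,\nu\big(B'_{2d(x)}(x')\big)&\text{otherwise.}\end{cases}$$

**Proposition 5.2.** *Let $\nu$ be $M$-balanced of radius $1$. There are positive constants $\eta,L_0,R_0,c,C$, depending only on $n$ and $M$, with the following property. Let $L\le L_0$ and $m(r):=e^{\eta I_\nu(r)}$. Then $m(r)\ge c\sqrt r$, and there is a smooth symmetric field $G$ in $\Omega_{R_0}$ with $\operatorname{div}^2G=0$ and*
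$$c\,m(|x|)W(x)\,I\le G(x)\le C\,m(|x|)W(x)\,I,\qquad|\nabla G|\le C\,\frac{m(|x|)W}{d}.$$

*Proof.* Take $r_k,\psi_k,\gamma_k$ from Lemma 3.3, and let $R_0=r_1/4$. Let $\sigma_k$ be the image of $\psi_k\nu$ under $y\mapsto\hat y$, and let $|\sigma_k|$ be its mass. Then
$$|\sigma_k|\le C/r_k,\qquad\int z\,d\sigma_k(z)=\gamma_ke_n. \tag{5.2}$$

We will fix a large integer $N$, and then choose $\eta=c_*\theta^N$, with $c_*$ small, and $L_0$ so small that $N|\gamma_k|\le\theta^N$ for all $k$. Until $N$ is fixed, constants do not depend on it. Define
$$m_k:=\exp\Big(\eta\sum_{i<k}\gamma_i\Big),\qquad c_k:=\frac{m_{k+1}-m_k}{\gamma_k},$$
with $c_k=\eta m_k$ if $\gamma_k=0$. Then
$$c_k\simeq\eta m_k,\qquad m_k/m_j\le e^{|k-j|/N}. \tag{5.3}$$
Also, $m_j\simeq m(r)$ for $r_{j+1}\le r<r_j$. Since $\theta\le1/8$, this gives $m(r)\ge c\sqrt r$.

Let $E_k(x):=r_k^{1-n}E(x/r_k)$, and set
$$G:=P+\sum_{k\ge0}c_kF_k,\qquad F_k:=K*\sigma_k-|\sigma_k|K+\gamma_kE_k.$$
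Each $F_k$ is smooth in $\Omega$ and satisfies $\operatorname{div}^2F_k=0$ there.

Fix $x\in\Omega_{R_0}$. Write $d=d(x)$, and define $j$ by $r_{j+1}\le|x|<r_j$. For $k<j$ we have $E_k=P$ near $x$, and $1+\sum_{k<j}c_k\gamma_k=m_j$. Hence $G=G_0+G_1+G_2$ near $x$, where
$$G_0=\Big(m_j-a_0|x|\sum_{k\le j+N}c_k|\sigma_k|\Big)P,\qquad G_1=\sum_{k\le j+N}c_k\,K*\sigma_k,$$
$$G_2=\sum_{j\le k\le j+N}c_k\gamma_kE_k+\sum_{k>j+N}c_kF_k.$$
We will use that $K(x-\hat y)\ne0$ implies $|x'-y|\le2d$ and $|x-\hat y|\simeq d$. In particular, $G_0$ and $G_2$ vanish near $x$ unless $|x'|\le16d$.

*Step 1: $G_0$ is nonnegative.* By (5.2) and (5.3),
$$|x|\sum_{k\le j+N}c_k|\sigma_k|\le C\eta\theta^{-N}m_j.$$
Thus $0\le G_0\le Cm_j|x|^{1-n}I$ if $c_*$ is small.

*Step 2: $G_2$ is small.* Let $k>j+N$. Then $\sigma_k$ is supported in $B_{|x|/4}$, and $E_k=\partial_nK$ near $x$. Expand $K(x-z)$ at $z=0$. By (5.2), the terms of order zero and one cancel in $F_k$. Therefore
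$$|\nabla^iF_k(x)|\le C_i\,r_k|x|^{-n-i},\qquad i\ge0.$$
Together with (5.3), this shows that the series converges in $C^\infty_{\rm loc}$. Using also $|E_k|\le C|x|^{1-n}$ and $N|\gamma_k|\le\theta^N$, we obtain
$$|G_2(x)|\le C\theta^N\eta\,m_jW(x). \tag{5.4}$$

*Step 3: $G_1$ is positive definite.* Let $\xi$ be a unit vector, and assume without loss of generality that $\xi_n\ge0$. Write $\xi'=|\xi'|e$ with $|e|=1$. At least one of the points $x'-\frac d8e$ and $x'-\frac{3d}8e$ has norm at least $d/8$. Call it $y_0$.

For $y\in B':=B'_{d/32}(y_0)$ we have $|x'-y|<d/2$ and
$$\xi\cdot(x-\hat y)\ge\tfrac{3}{32}|\xi'|d+\tfrac{9}{10}\xi_nd\ge cd.$$
Hence $K(x-\hat y)\xi\cdot\xi\ge cd^{2-n}$ on $B'$.

Moreover, $|y|\simeq|x|$ on $B'$. So, for $N$ large, $\sum_{k\le j+N}c_k\psi_k\ge c\eta m_j$ on $B'$. Finally, $d^{2-n}\nu(B')\ge cW(x)$. If $|x'|\le16d$, this follows from (B1) and (B2), because $|y_0|\simeq d\simeq|x|$. Otherwise it follows from (B1), because $B'_{2d}(x')\subset B'_{4d}(y_0)$ and $|y_0|\ge15d$. Therefore
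$$G_1(x)\ge c\,\eta\,m_jW(x)\,I. \tag{5.5}$$

*Step 4: conclusion.* Fix $N$ so large that the right-hand side of (5.4) is at most half the lower bound in (5.5). This proves the lower bound for $G$.

For the remaining bounds, note that
$$|G_1|+d|\nabla G_1|\le Cd^{2-n}\sum_{k\le j+N}c_k\int_{B'_{2d}(x')}\psi_k\,d\nu.$$
Only indices $j-3\le k\le j+N$ contribute, so this is at most $Cm_jW$, where $C$ may now depend on $N$. The fields $G_0$ and $G_2$ are $O(m_j|x|^{1-n})$, their gradients are $O(m_j|x|^{-n})$, and they vanish unless $|x'|\le16d$. ∎

## 6. Barriers

In this section $L$ is arbitrary, and $\omega$ is a bounded concave modulus that is $C^1$ and positive on $(0,\infty)$. Let $\mathcal F$ be one of $\mathcal M^\pm$. Let $V$ solve $\mathcal F(D^2V)=0$ in $\{|x'|<1,\ 0<d<1\}$, with boundary data $d$.

In $\{|x'|\le3/4,\ 0<d\le3/4\}$ we have
$$c\,V/d\le\partial_nV\le|\nabla V|\le CV/d,\qquad|D^2V|\le CV/d^2. \tag{6.1}$$
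The upper bounds are interior estimates. For the lower bound, comparison of $V$ with its vertical translates gives $\partial_nV\ge0$, and so $\partial_nV$ satisfies the Harnack inequality. By Theorem 3.1, $V$ falls to half of $V(x)$ on the vertical segment below $x$ before reaching height $cd(x)$. The mean value theorem and the Harnack inequality give the claim.

For $0<\tau\le\tau_0\le1/16$, define
$$\widetilde V(x,\tau):=V(x+\sqrt\tau e_n),\qquad Z:=V^{1+\delta}\,\widetilde V^{-\delta}.$$
Since $0\le\partial_n\log V\le C/d$, we can fix $\delta\in(0,1)$ such that
$$\frac d{d+\sqrt\tau}\le\frac ZV\le1. \tag{6.2}$$
Finally, set
$$\Theta(\tau):=3\sqrt\tau\,\omega(\sqrt\tau),\qquad\epsilon(\tau):=N_1\omega(\sqrt\tau),\qquad a(\tau):=\exp\Big(-N_2\int_\tau^{\tau_0}\omega(\sqrt s)\frac{ds}s\Big).$$

**Lemma 6.1.** *For suitable $N_1,N_2,\tau_0$ we have $\epsilon\le1/4$, and the functions*
$$\underline w:=a\,(V+\epsilon Z)(x-\Theta e_n,\tau),\qquad\overline w:=a^{-1}(V-\epsilon Z)(x+\Theta e_n,\tau)$$
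*satisfy*
$$\partial_\tau\underline w+\mathcal F(D^2\underline w)\ge0,\qquad\partial_\tau\overline w+\mathcal F(D^2\overline w)\le0$$
*whenever the shifted point lies in $\{|x'|<1/2,\ 0<d<1/2\}$.*

*Proof.* Put $\mathbf p=\nabla V/V-\nabla\widetilde V/\widetilde V$. Differentiating twice,
$$D^2Z=(1+\delta)\frac ZVD^2V+J,\qquad J:=\delta(1+\delta)Z\,\mathbf p\otimes\mathbf p-\delta Z\,\frac{D^2\widetilde V}{\widetilde V}.$$
By (6.1), $|\mathbf p|^2\ge c/d^2-C/\tau$ and $|D^2\widetilde V|\le C\widetilde V/\tau$. Combining this with (6.2),
$$\mathcal M^-(J)\ge c\frac Z{d^2}-C\frac V\tau\ge c\frac V{d\sqrt\tau}-C'\frac V\tau.$$
We also have $|\partial_\tau Z|\le CV/\tau$ and $|\nabla Z|\le CV/d$. By concavity, $|\epsilon'|\le\epsilon/\tau$ and $|\Theta'|\le C\omega(\sqrt\tau)/\sqrt\tau$.

Assume $\epsilon\le1/4$. The coefficient of $D^2V$ in $D^2(V\pm\epsilon Z)$ is then positive, and $\mathcal F(D^2V)=0$. So both $a^{-1}(\partial_\tau\underline w+\mathcal F(D^2\underline w))$ and $-a(\partial_\tau\overline w+\mathcal F(D^2\overline w))$ are bounded below by
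$$\omega(\sqrt\tau)\,V\Big(\frac{cN_1-C}{d\sqrt\tau}+\frac{N_2/2-CN_1}{\tau}\Big),$$
evaluated at the shifted point. Choose $N_1$ large, then $N_2$ large, and then $\tau_0$ so small that $\epsilon\le1/4$. ∎

## 7. Growth, nondegeneracy and regularity in Lipschitz domains

We begin with the growth formula.

*Proof of Theorem 1.1(a).* By Section 2.2 and the Harnack inequality along the $x_n$-axis, we may assume that $L\le1/10$ and $u\in C(\overline{\Omega_1})$.

Suppose first that the coefficients are smooth. Let $r_k=\vartheta^k/4$, and let $\chi_k$ and $m_k$ be given by Proposition 4.2 at the scale $r_k$. The functions $\psi_k=\chi_{k+1}-\chi_k$ are nonnegative and vanish outside $\{r_{k+2}\le|z|<r_k\}$. They add up to $1$ in $B_{r_1}\setminus\{0\}$, and
$$\int z\,\psi_k\,d\kappa=(m_{k+1}-m_k)\,e_n.$$
Define
$$c_k:=\frac{\log m_{k+1}-\log m_k}{m_{k+1}-m_k}\simeq\frac{U(r_k)}{r_k},$$
with $c_k=1/m_k$ if $m_{k+1}=m_k$. Let $\nu$ be the projection of $\sum_kc_k\psi_k\kappa$ onto $\mathbb R^{n-1}$, and let $R=r_1/8$.

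In $B'_{4R}\setminus\{0\}$, the density of $\nu$ with respect to the projection of $\kappa$ is comparable to $U(|y|)/|y|$. So Lemma 4.1 gives (B1) and (B2). Moreover, $c_k\int|z|\psi_k\,d\kappa\le C$ by (4.1). Hence, for $\rho<R$ with $r_{j+1}\le\rho<r_j$,
$$\int_{\rho\le|y|<R}\hat y\,d\nu(y)=\sum_{k<j}c_k\int z\psi_k\,d\kappa+O(1)=\log\frac{m_j}{m_0}\,e_n+O(1).$$
The first $n-1$ components give (B3). The last one gives the theorem, since $m_j/m_0\simeq\rho\,U(1/2)/U(\rho)$.

In general, mollify the coefficients, and let $u_i$ solve the mollified equations in $\Omega_1$ with boundary data $u$. The Alexandrov–Bakelman–Pucci estimate and the uniform boundary continuity give $u_i\to u$ uniformly, as in [Saf08, Lemma 2.2].

A subsequence of the corresponding measures converges weakly in $B'_{2R}\setminus\{0\}$. Conditions (B1) and (B2) pass to the limit with $M^2$ in place of $M$. So do (B3) and the growth formula, with larger constants, because replacing sharp truncations by continuous ones changes the integrals by $O(1)$. ∎

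*Proof of Theorem 1.1(b).* We may assume that $\nu$ has radius $1$. It suffices to treat the case $L\le L_0$, $\varepsilon=\eta$, with the constants of Proposition 5.2. Indeed, if $\varepsilon L\le\eta L_0$, we apply that case to $(\varepsilon/\eta)\Gamma$ and undo the stretching.

Let $A=G/\operatorname{tr}G$ in $\Omega_{R_0/2}$, interpolated smoothly to the identity outside $B_{R_0}$. This matrix is uniformly elliptic, and $|\nabla A|\le C/d$. Let $u$ be a positive solution that vanishes on $\partial\Omega$ near $0$. Near the origin, $G:D^2u=0$, and the Schauder and Harnack estimates give $|\nabla u|\le Cu/d$. Set
$$U(r):=u(re_n),\qquad q(r):=m(r)U(r)/r.$$
We must show that $q$ is comparable to a positive constant. All radii below are small.

Let $\mathcal A_r=\Omega\cap\{r/2\le|x|\le r\}$. By Fubini's theorem and (B2),
$$\int_{\mathcal A_r\cap\{h/2<d\le h\}}|G|\le C\,\frac{m(r)h^2}r,\qquad0<h\le2r.$$
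Summing over dyadic heights,
$$\int_{\mathcal A_r}\frac{|G|}d\le Cm(r),\qquad\int_{\mathcal A_r\cap\{d>h\}}\frac{|G|}{d^2}\le C\frac{m(r)}r\log\frac{4r}h. \tag{7.1}$$

Fix a smooth function $\Psi$ with $\Psi=0$ on $(-\infty,1]$, $\Psi''>0$ on $(1,2)$, and $\Psi'=1$ on $[2,\infty)$. Put $w_t=t\Psi(u/t)$. Let $\zeta_r\in C_c^\infty(B_r)$ be a standard cutoff, equal to $1$ on $B_{r/2}$. Then $\zeta_rw_t\in C_c^\infty(\Omega)$, and $\operatorname{div}^2G=0$ gives
$$\mathcal E(t,r):=\int\zeta_r\,\frac{\Psi''(u/t)}t\,G\nabla u\cdot\nabla u=\Phi_r(w_t),$$
where
$$\Phi_r(w):=-\int\big(2\,G\nabla\zeta_r\cdot\nabla w+w\,G:D^2\zeta_r\big).$$
We have $u\le CU(r)$ in $\mathcal A_r$, $|w_t-u|\le2t$, and $|\nabla(w_t-u)|\le Ct/d$. So (7.1) yields
$$|\Phi_r(u)|\le Cq(r),\qquad|\mathcal E(t,r)-\Phi_r(u)|\le Ct\,\frac{m(r)}r. \tag{7.2}$$

*The flux $\Phi_r(u)$ does not depend on $r$.* By Theorem 3.1, $u>t$ implies $d\ge ct^{1/\alpha}$. Hence, for fixed $r'<r$, (7.1) gives
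$$|\mathcal E(t,r)-\mathcal E(t,r')|\le Ct\int_{\{r'/2\le|x|\le r,\ u>t\}}\frac{|G|}{d^2}=O\big(t\log(1/t)\big).$$
Letting $t\to0$ in (7.2), we get $\Phi_r(u)=\Phi_{r'}(u)=:\Phi$.

*Lower bound for the flux.* Fix $r$, and let $\rho\le r/8$. By the Harnack inequality, $u\ge2t$ in $B_{\rho/4}(\rho e_n)$ for $t=cU(\rho)$. By Theorem 3.1, $u\le t$ in $B_{\delta\rho/4}(\delta\rho e_n)$ for a fixed small $\delta$. Both balls lie in the convex set
$$S=\{|x'|<x_n,\ \delta\rho/2<x_n<2\rho\}.$$
On $S$ we have $\zeta_r=1$ and $G\ge c\,m(\rho)\rho^{1-n}I$.

The function $g=\int_0^{u/t}\sqrt{\Psi''}$ vanishes on one of the balls and equals a fixed positive constant on the other. By the Poincaré inequality, $\int_S|\nabla g|^2\ge c\rho^{n-2}$. Thus
$$\mathcal E(t,r)\ge t\int_SG\nabla g\cdot\nabla g\ge c\,q(\rho).$$
By (7.2),
$$\Phi\ge U(\rho)\Big(c\,\frac{m(\rho)}\rho-C\,\frac{m(r)}r\Big).$$
Since $m(\rho)/\rho\to\infty$, we obtain $\Phi\ge\frac c2q(\rho)>0$ for small $\rho$. Also $\Phi\le Cq(\rho)$ by (7.2). Hence $q(\rho)\simeq\Phi$. ∎

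The characterization follows by comparison with extremal solutions.

*Proof of Theorem 1.2.* Assume $L\le1/10$. If (H) or (L) fails, Theorem 1.1(b) provides a solution that violates the corresponding property.

Assume (H), and let $u$ be a positive supersolution in $\Omega_r$. Solve $\mathcal M^-v=0$ in $\Omega_{r/2}$ with nonzero continuous data between $0$ and $u$, compactly supported in $\Omega\cap\partial B_{r/2}$. Then $0<v\le u$. Since $v$ solves a linear equation, Theorem 1.1(a) gives $v(\rho e_n)\ge c\rho$.

Assume (L), and let $u$ be a subsolution with $u\le0$ on $\partial\Omega\cap B_r$. Solve $\mathcal M^+v=0$ in $\Omega_{r/2}$ with nonzero continuous data that dominate $u^+$ and vanish near $0$. By Theorems 3.1 and 1.1(a),
$$\sup_{\Omega_\rho}u\le\sup_{\Omega_\rho}v\le Cv(\rho e_n)\le C\rho.\qquad∎$$

*Proof of Theorem 1.3.* (a) By Theorem 1.2, both properties hold if and only if every $I_\nu$ is bounded. By doubling, the integral of $\beta_\mu$ converges if and only if $\sum_k\beta_\mu(2^{-k})$ does.

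Assume the integral condition. Let $\nu$ be balanced, of radius $1$ after a dilation, and let $\mu=|y|^n\nu$. The measures $\psi_k\nu$ of Lemma 3.3 annihilate linear functions, so $|\gamma_k|\le C\beta_\mu(r_k)$. By Lemma 3.4(i), the series $\sum|\gamma_k|$ converges, and $I_\nu$ is bounded.

Conversely, assume that every $I_\nu$ is bounded. Given $\mu$, take $\nu$ from Lemma 3.4(ii). For large $k$, let the linear function $\ell_k$ attain
$$b_k:=\min_\ell\int_{A_k\cup A_{k+1}}|\Gamma-\ell|\,d\nu.$$
By the Hahn–Banach theorem, there is $g_k$, vanishing outside $A_k\cup A_{k+1}$, with
$$|g_k|\le1,\qquad\int y\,g_k\,d\nu=0,\qquad\int\Gamma g_k\,d\nu=b_k.$$
The measure $\tilde\nu=(1+\frac14\sum_kg_k)\nu$ is balanced, and
$$I_{\tilde\nu}(2^{-j})-I_\nu(2^{-j})=\tfrac14\sum_{k<j}b_k+O(1).$$
Hence $\sum b_k<\infty$. Lemma 3.2 on $A_{k+1}$ gives
$$|\nabla\ell_k-\nabla\ell_{k+1}|\le C(b_k+b_{k+1}). \tag{7.3}$$
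For $j\ge k$ we have $d\mu\le C2^{-j}\mu(B'_{2^{-k}})\,d\nu$ on $A_j$. Therefore
$$\beta_\mu(2^{-k})\le C\sum_{j\ge k}2^{k-j}\sum_{i=k}^jb_i\le C\sum_{i\ge k}2^{k-i}b_i,$$
which is summable in $k$.

(b) Take $b_k$ and $\ell_k$ as above, with $\mu$ equal to Lebesgue measure. Write
$$\max_{\overline{A_k}}|\Gamma-\ell_k|=2^{-k}\delta_k,$$
and let $y_k$ be a maximum point. By (7.3), the $\ell_k$ converge. Since $\Gamma$ is Lipschitz and $b_k\to0$, we have $\delta_k\to0$. So $\Gamma$ is differentiable at $0$.

Fix $\varepsilon\in(0,1)$, and consider the weight
$$\varpi(y):=\Big(\frac{\operatorname{dist}(y,\{y_k\}_k)}{|y|}\Big)^{\varepsilon+1-n}.$$
Near each $A_k$, it is comparable to a sum of boundedly many doubling weights $(2^k|y-y_j|)^{\varepsilon+1-n}$. Thus $\varpi|y|^{-n}dy$ satisfies (B1) and (B2), and $\mu'=\varpi\,dy$ is doubling near $0$. Let $\nu',b_k',\ell_k'$ correspond to $\mu'$.

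Since $\varpi\ge c$, we have $|\nabla\ell_k-\nabla\ell'_k|\le C(b_k+b_k')$. Moreover, $|\Gamma-\ell_k|\ge2^{-k-1}\delta_k$ within distance $c2^{-k}\delta_k$ of $y_k$. Consequently,
$$\delta_k^{1+\varepsilon}\le C\int_{A_k}|\Gamma-\ell_k|\,d\nu'\le C(b_k+b_k').$$
By (7.3), $\beta_\infty(2^{-k})\le C\sum_{j\ge k}2^{k-j}(\delta_j+b_j)$. This sequence belongs to $\ell^{1+\varepsilon}$, as claimed.

For the last assertion, take $0\le\varphi\in C_c^\infty(B'_{1/4})$ with $\varphi(0)=1$, and set
$$\Gamma(y)=\sum_{k\ge1}\frac{2^{-k}}k\,\varphi\big(\sqrt k\,(2^ky-e_1)\big).$$
Then $\Gamma\in C^1$. Evaluating at $\pm2^{-k}e_1$ shows that $\beta_\infty(2^{1-k})\ge c/k$.

On the other hand, (B1) implies the reverse doubling bound $\nu(B'_{\delta s}(y))\le C\delta^{\alpha}\nu(B'_s(y))$ for some $\alpha>0$. So $0\le I_\nu\le C\sum k^{-1-\alpha/2}$ for every balanced $\nu$, and both properties hold.

(c) If $\Gamma$ has a sign, $I_\nu$ is monotone. By Lemma 3.4, the balanced measures coincide near $0$, up to bounded factors, with the measures $\mu/(|y|\mu(B'_{|y|}))$. Now apply Theorem 1.2. ∎

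It remains to treat parabolic equations.

*Proof of Theorem 1.4.* Extend $\omega$ by a constant for $s\ge2$, and replace it by $r\int_r^\infty\omega(s)s^{-2}ds$. This function dominates $\omega$ and satisfies the assumptions of Section 6. The replacement increases $\int_\rho^1\omega(s)\frac{ds}{s}$ by at most a constant. By concavity and monotonicity,
$$\varrho\,\omega(\varrho)\le2|x'|\,\omega(|x'|)+2|t|^{1/2}\omega(|t|^{1/2}). \tag{7.4}$$

Define the Lipschitz functions $\Gamma_\pm(y):=\Gamma(y)\pm3|y|\omega(|y|)$. Replacing $\Gamma$ by $\Gamma_\pm$ changes $I_\nu(\rho)$ by $O\big(1+\int_\rho^1\omega(s)\frac{ds}s\big)$. After a dilation, we may assume that the hypotheses hold in a cylinder containing all the sets below. Given a small $\rho$, we use Lemma 6.1 with $\tau=\rho^2-t$.

(a) Build $V$ and $\underline w$ from $\Gamma_+$, with $\mathcal F=\mathcal M^-$. Then $\partial_t\underline w-\mathcal L\underline w\le0$ in
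$$\{|x'|<1/2,\ \ 0<x_n-\Gamma_+(x')-\Theta(\tau)<1/2,\ \ \rho^2\le\tau<\tau_0\}.$$
By (1.1) and (7.4), this set is contained in $\mathcal O$. The barrier vanishes on its lower graph.

Since $3>2$, the rest of the parabolic boundary lies in a compact subset of $\mathcal O$ that does not depend on $\rho$. There $u\ge c$ and $\underline w\le2$. By comparison, $u\ge c\underline w$. Since $\Theta(\rho^2)\le\rho/2$ for small $\rho$,
$$u(\rho e_n,0)\ge c\,a(\rho^2)\,V(\rho e_n). \tag{7.5}$$
Theorem 1.1(a), applied to $V$, gives the result.

(b) Build $V$ and $\overline w$ from $\Gamma_-$, with $\mathcal F=\mathcal M^+$. We compare in
$$\mathcal O\cap\{|x'|<1/2,\ \ x_n-\Gamma_-(x')+\Theta(\tau)<1/2,\ \ \rho^2\le\tau<\tau_0\}.$$
By (1.2) and (7.4), $\overline w$ is a positive supersolution there. On the part of the parabolic boundary that does not belong to the lateral boundary of $\mathcal O$, it is bounded below uniformly in $\rho$. Hence $u\le C\overline w$, and Theorem 3.1 gives
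$$\sup_{\mathcal O\cap Q_\rho}u\le C\,a(\rho^2)^{-1}V(\rho e_n). \tag{7.6}$$
We conclude again by Theorem 1.1(a).

(c) Sufficiency follows from (a) and (b). For necessity, note that $a(\rho^2)\simeq1$, and that (H) and (L) are unchanged when $\Gamma$ is replaced by $\Gamma_\pm$.

Suppose that (H) fails. Theorem 1.1(b) gives an elliptic operator $\mathcal L_0$ and a positive solution $v$ above $\Gamma_-$, vanishing on that graph near $0$, with $\liminf v(\rho e_n)/\rho=0$. Let $\mathcal F=\mathcal M^-$, with the ellipticity constants of $\mathcal L_0$, and build $V$ from $\Gamma_-$. Then $\mathcal L_0V\ge0$. Comparing $V$ with the $\mathcal L_0$-solution that has the same boundary data, and using Theorem 3.1, we get $V\le Cv$ near $0$.

Let $u$ solve $\partial_tu=\mathcal M^-(D^2u)$ in $\mathcal O$ near the origin, with the height above the lateral boundary as boundary data. It is obtained by Perron's method, and it attains its data because of the exterior density of the domain. It is positive and classical in the interior [Wan92], so it solves a linear uniformly parabolic equation.

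The comparison in (b) applies to $u$ with this choice of $\mathcal F$. So (7.6) holds, and $\liminf u(\rho e_n,0)/\rho=0$.

If (L) fails, argue in the same way with $\Gamma_+$ and $\mathcal F=\mathcal M^+$. Now $\limsup v(\rho e_n)/\rho=\infty$ and $V\ge cv$ near $0$. By (7.5), $u(\rho e_n,0)/\rho$ is unbounded. ∎
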